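\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\ag}{\mathfrak{a}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bff}{\mathbf{f}}
\renewcommand{\phi}{\varphi}

\newtheorem{theo}{{\sc Theorem}}
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}

\title[Hypersurfaces through a fixed subvariety]{The Kobayashi conjecture
for hypersurfaces through a fixed subvariety}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract} We prove that a generic hypersurface of large degree
containing a given subscheme $Z$ of $\PP^n$ is Kobayashi hyperbolic modulo
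$Z$. We also give examples of explicit degree whose entire curves all lie
in $Z$. It follows that every hyperbolic projective variety lies on a
smooth hyperbolic hypersurface, that three conjectures of Lang and Demailly
reduce to smooth hypersurfaces, and that containing a rational curve is not
a constructible condition on smooth hypersurfaces.
\end{abstract}

\maketitle

Kobayashi's conjecture that a generic hypersurface of large degree in
$\PP^n$ is hyperbolic was proved by Siu \cite{Si} and by Brotbek
\cite{Bro}. Examples in all dimensions had been found earlier by Masuda and
Noguchi \cite{MaNo}, and examples of quadratic degree by Siu and Yeung
\cite{SY} and by Shiffman and Zaidenberg \cite{ShZa}. Riedl and Yang
\cite{RY} deduced the conjecture from degeneracy theorems of the type proved
by Diverio, Merker and Rousseau \cite{DMR}, and B\'erczi and Kirwan
\cite{BK} obtained a polynomial degree bound. Very recently Guo, Hou and Xie
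\cite{GHX} showed that for large $n$ and $d\ge 2n-2$, the nonhyperbolic
hypersurfaces of degree $d$ form a set of real Hausdorff codimension
$2(d-2n+3)$.

These results leave open what happens when the hypersurface is required to
contain a fixed subvariety $Z$. Containing a curve already imposes at least
$d+1$ conditions, so the whole linear system may lie in the exceptional set
of the theorems above. It certainly does if $Z$ is not hyperbolic. The most
one can ask is that a generic member $X$ be {\it hyperbolic modulo\/} $Z$
\cite{Ko}, which means that the Kobayashi pseudodistance satisfies
$d_X(p,q)>0$ whenever $p\notin Z$ and $q\ne p$. This forces every entire
curve (nonconstant holomorphic map $\C\to X$) to lie in $Z$. Brody's theorem
\cite{Br} does not provide a converse, so one has to work with disks.

Our main result establishes this relative form of the conjecture for every
$Z$. Throughout, ``generic'' means ``in a nonempty Zariski open set.''

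\begin{theo}\label{main} For $n\ge2$ and $N\ge0$ there is a constant
$C=C(n,N)$ with the following property. Let $Z\subsetneq\PP^n$ be the
subscheme defined by forms $g_0,\dots,g_N$ of degree $e\ge1$, and let
$\delta\ge Ce$. Then for generic forms $F_0,\dots,F_N$ of degree $\delta$,
the hypersurface
$$X=\Big\{z\in\PP^n:\ \sum_{i=0}^N g_i(z)F_i(z)=0\Big\}$$
is hyperbolic modulo $Z$, and every irreducible curve $\Gamma\subset X$ not
contained in $Z$ has geometric genus at least $1+\frac12\deg\Gamma$. The
open set of tuples $(F_i)$ can be chosen independently of the $g_i$.

In particular, a generic hypersurface of sufficiently large degree
containing a given closed subscheme $Z\subsetneq\PP^n$ is hyperbolic modulo
$Z$.
\end{theo}

We treat the $g_i$ as moving coefficients. Siu \cite{Si} considered
equations whose coefficients vary slowly along an entire curve; here they
may grow faster than the curve itself. The proof adapts to this situation
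Siu's construction of jet differentials, his slanted vector fields (see also
\cite{Pa,Me,DMR}), and the passage from a generic point to all points due to
Riedl and Yang \cite{RY}.

We do not compute $C$. If one asks only that the entire curves lie in $Z$,
then sums of powers give an explicit degree. The next theorem combines the
use of polynomial coefficients in Borel's lemma, as in \cite{SY}, with the
dimension count of \cite{ShZa}.

\begin{theo}\label{explicit} Let $n$, $Z$, $g_i$, $e$ be as in
Theorem~\ref{main}, and let $m=5n-4$, $\delta\ge m^2+2mne$. Then for generic
linear combinations $b_1,\dots,b_m$ of the $g_i$ and generic linear forms
$\ell_1,\dots,\ell_m$, every entire curve in
$$X=\Big\{z\in\PP^n:\ \sum_{j=1}^m b_j(z)\,\ell_j(z)^\delta=0\Big\}$$
lies in $Z$. Such hypersurfaces therefore exist in every degree
$d\ge5n^2(2e+5)$.
\end{theo}

Since $Z$ is arbitrary, questions about any projective variety, singular or
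not, can be transferred to smooth hypersurfaces. We give two applications.

\begin{cor}\label{reduction} Every projective variety $Z$ embeds in a smooth
hypersurface $X$ that is hyperbolic modulo $Z$. If $Z$ is smooth of dimension
$\nu\ge1$, one can take $X\subset\PP^{2\nu+1}$. If $Z$ is hyperbolic, so is
$X$. Each of the following conjectures holds for all projective varieties if
it holds for all smooth hypersurfaces:
\begin{enumerate}
\item[(a)] {\rm (Lang \cite{La})} a variety that receives no nonconstant
morphism from an abelian variety is hyperbolic;
\item[(b)] {\rm (Lang \cite{La})} a hyperbolic variety over a number field
has finitely many rational points;
\item[(c)] {\rm (Demailly \cite{De})} an algebraically hyperbolic variety is
hyperbolic.
\end{enumerate}
\end{cor}

\begin{cor}\label{rational} For every sufficiently large $d$, the smooth
hypersurfaces of degree $d$ in $\PP^7$ that contain a rational curve do not
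form a constructible set. The least degree of a rational curve on such a
hypersurface is unbounded.
\end{cor}

\medskip The proof of Theorem~\ref{main} rests on four lemmas. Fix $r\ge2$
and $\delta\ge r$, and put $k=r-1$. In these lemmas, {\it bounded\/} always
means bounded in terms of $r$ alone. Let $W$ be the space of tuples
$F=(F_0,\dots,F_k)$ of polynomials of degree $\le\delta$ in
$y=(y_1,\dots,y_r)$. We write $F=\sum a_{i\beta}y^\beta e_i$, where
$e_0,\dots,e_k$ is the standard basis. In affine coordinates $(u,w)$, with
$u_0=1$, the polynomial
$$\Phi=\sum_{i=0}^k u_iF_i(w)$$
defines a hypersurface $H_F\subset\PP^k\times\PP^r$ of bidegree $(1,\delta)$.

A $k$-jet in this chart is written $\gamma(t)=(u(t),w(t))$, where
$$u_i(t)=u_i+\sum_{j=1}^k u_{ij}t^j\quad(1\le i\le k),\qquad
w_l(t)=w_l+\sum_{j=1}^k w_{lj}t^j\quad(1\le l\le r)\,,$$
and $u_0(t)=1$. All series are taken modulo $t^{k+1}$. Let $\xi$ denote the
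$M=2rk$ variables $u_i,u_{ij},w_{lj}$, and let $R=\C[a,w,\xi]$. We give
$u_{ij}$ and $w_{lj}$ weight $j$, and all other variables weight $0$. Put
$$E(t)=\Phi(\gamma(t))=\sum_{j=0}^kE_jt^j\,,\qquad
G=1+\sum_{l=1}^r w_l^{2\delta}\,.$$
Then $E_j$ has weight $j$, degree $\le\delta$ in $w$, and degree $\le r$ in
$\xi$. For fixed $F$, the equations $E_0=\dots=E_k=0$ define the space $J_F$
of $k$-jets of the affine part of $H_F$. Let $\ag\subset R$ be the radical of
the ideal $(G,E_0,\dots,E_k)$.

\begin{lem}\label{count} There is a weighted homogeneous $Q\in\ag$, of degree
$<\delta$ in $w$ and of bounded degree in $\xi$, that does not vanish
identically on $J_F$ for generic $F$.
\end{lem}

\begin{proof} We work over an algebraic closure of $\C(a)$, with $F$ the
generic point of $W$. By Bertini's theorem $H_F$ is smooth and irreducible.
Thus $J_F$ is irreducible of dimension $M$, and $Y=J_F\cap\{G=0\}$ has pure
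dimension $M-1$.

For $q\ge1$, the polynomials of degree $<\delta$ in $w$ and $\le q$ in $\xi$
are the sections of the very ample bundle $L=\ocal(\delta-1,q)$ on
$\PP^r\times\PP^M$. They form a space of dimension at least
$\delta^rq^M/(r!\,M!)$. By B\'ezout's inequality, the $L$-degrees of the
components of $\overline Y$ add up to at most
$$L^{M-1}\cdot\ocal(2\delta,r)^{r+1}\le C_1\delta^rq^{M-1}\,,$$
with $C_1$ bounded. An irreducible variety of dimension $M-1$ and degree $D$
imposes at most $D+M-1\le MD$ conditions on hyperplanes. So for a bounded $q$,
some nonzero section of $L$ vanishes on $Y$. As $Y$ is defined over $\C(a)$,
we can take this section over $\C(a)$. After multiplication by a nonzero
polynomial in $a$, it lies in $\ag$. The ideal $\ag$ is weighted homogeneous,
and we let $Q\in\ag$ be a nonzero homogeneous component.

If $u_i(t)=t^i$ for all $i$ and $w(t)$ is constant, then $E_j=F_j(w)$. These
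$r$ generic polynomials in $w$ have $\delta^r$ simple common zeros. Hence so
do $E_0,\dots,E_k$ for generic $\xi$. These zeros form a reduced complete
intersection of $r$ hypersurfaces of degree $\delta$ in $\PP^r$, so they lie
on no hypersurface of degree $<\delta$. Since $Q(\cdot,\xi)\ne0$ for generic
$\xi$, the polynomial $Q$ does not vanish on $J_F$.
\end{proof}

We call an element of $\ag$ {\it small\/} if its degree in $\xi$ is bounded
and its degree in $w$ exceeds $\delta$ by at most a bounded amount.

\begin{lem}\label{identity} There are an integer $A=A(r)\ge1$ and a
polynomial $h\in\C[a,u,w]$, not vanishing identically on $H_F$ for generic
$F$, such that for every $l$ the product $w_{l1}^Ah$ is a $\C[w]$-linear
combination of small elements.
\end{lem}

\begin{proof} We first construct $h$. Let $x,x'$ be two of the coordinates
$(u,w)$, let $v=\Phi_{x'}\partial_x-\Phi_x\partial_{x'}$, and let
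$1\le j\le k$. The rule $\theta\gamma(t)=t^jv(\gamma(t))$ defines a
$\C[a]$-derivation $\theta$ of $R$. It kills $u$, $w$ and $E(t)$, it lowers
weights by $j$, and its values on the variables have bounded degree in $\xi$.
Over a smooth point of $H_F$, one of the series $\Phi_{x'}(\gamma(t))$ is
invertible. Hence these derivations span the tangent spaces of the fiber of
$J_F$ over that point.

This fiber is an affine space, and a homogeneous polynomial of positive
weight vanishes at the constant jet. If such a polynomial is not identically
zero on $J_F$, it is therefore nonconstant on some fiber, and one of its
derivatives by a $\theta$ is not identically zero on $J_F$. Starting with the
$Q$ of Lemma~\ref{count} and $F$ generic, we reach in a bounded number of
steps an element $h=\theta_1\cdots\theta_\nu Q$ of weight $0$ that is not
identically zero on $H_F$.

The $\theta$ have large degree in $w$, so we now decompose them. Call a
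derivation of $R$ {\it tame\/} if it kills $w$ and $E(t)$ and if its values on
the variables have bounded degree in $(w,\xi)$. A tame derivation kills
$G,E_0,\dots,E_k$, and hence preserves the radical $\ag$. Thus it is
$\C[w]$-linear and takes small elements to small elements. Fix $l$, and put
$s=w_{l1}$ and $\sigma=s^{k(k+1)/2}$. We claim that
\begin{equation}\label{tame}
\sigma^2\theta\ \text{ is a $\C[w]$-linear combination of tame derivations.}
\end{equation}

To $p=\sum p_{i\beta}y^\beta e_i\in R\otimes W$ we associate the derivation
$\partial_p=\sum p_{i\beta}\,\partial/\partial a_{i\beta}$. It satisfies
$$\partial_pE(t)=\ev(p):=\sum p_{i\beta}\,u_i(t)\,w(t)^\beta\,.$$
The series $(w_l(t)-w_l)^j$, $0\le j\le k$, are expressed in terms of the
$t^j$ by a triangular matrix of determinant $\sigma$. So for every series
$\psi$ with coefficients in $R$, there is a unique $R$-linear combination
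$\tau_\psi(y)$ of the $(y_l-w_l)^j$, $0\le j\le k$, such that
$\tau_\psi(w(t))=\sigma\psi$. The map $\psi\mapsto\tau_\psi$ is $R$-linear and
raises degrees in $(w,\xi)$ by a bounded amount.

Let $\zeta$ be a variable of weight $j\ge1$. Then $\partial_\zeta E(t)$ is a
$\C[a]$-linear combination of series $t^ju_i(t)w(t)^\beta$ with $0\le i\le k$
and $|\beta|\le\delta$. Write $\beta=\beta'+\beta''$ with
$|\beta'|\le\delta-k$ and $|\beta''|\le k$. Then
$$\sigma\,t^ju_i(t)w(t)^\beta=\ev\big(y^{\beta'}\tau_\psi\,e_0\big)\,,\qquad
\psi=t^ju_i(t)w(t)^{\beta''}\,.$$
Hence there is $p_\zeta\in R\otimes W$, of bounded degree in $(w,\xi)$, such
that $\sigma\partial_\zeta-\partial_{p_\zeta}$ is tame. We have
$$\sigma\theta=\sum_\zeta\theta(\zeta)\,
(\sigma\partial_\zeta-\partial_{p_\zeta})+\partial_p\,,\qquad
p=\sum_\zeta\theta(\zeta)\,p_\zeta\,,$$
and $\ev(p)=0$ because $\theta$ kills $E(t)$.

Taylor expansion at $y=w$ gives $p=p'+p''$, where
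$$p'=\sum_{i}\sum_{|\beta|\le k}c_{i\beta}(y-w)^\beta e_i$$
and $p''$ is an $R$-linear combination of the $y^{\beta'}(y-w)^\beta e_i$ with
$|\beta|=k+1$ and $|\beta'|\le\delta-k-1$. The latter are killed by $\ev$ and
define tame derivations. So do the elements
$$q_{i\beta}=\sigma(y-w)^\beta e_i-\tau_{\ev((y-w)^\beta e_i)}\,e_0\,,\qquad
|\beta|\le k\,.$$
Since $\ev(p')=0$, we have $\sigma p'=\sum c_{i\beta}q_{i\beta}$. Thus
$\sigma^2\theta$ is an $R$-linear combination of tame derivations, and all
the coefficients have bounded degree in $\xi$. A tame derivation stays tame
when multiplied by a monomial in $(a,\xi)$ of bounded degree in $\xi$. This
proves \eqref{tame}.

Now suppose that $s^bP$ is a $\C[w]$-linear combination of small elements. By
\eqref{tame}, so is
$$\sigma^2s^{b+1}\,\theta P
=s\,\sigma^2\theta(s^bP)-b\,\sigma^2\,\theta(s)\,s^bP\,.$$
We start with $P=Q$, $b=0$, and apply this $\nu$ times. Since $\nu$ is bounded,
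so are all the resulting exponents and increases in degree. Multiplying by a
further power of $s$, we get an exponent $A$ that depends only on $r$.
\end{proof}

Let $\Delta$ be the unit disk, and let $\mathcal M_\rho$ denote the mean over
the circle $|t|=\rho$. For a holomorphic map $w$ from $\Delta$ or $\C$ to a
projective space, with reduced representation $\bw$, put
$$T_w(\rho)=\mathcal M_\rho\log\|\bw\|-\log\|\bw(0)\|\,.$$
This is nonnegative and nondecreasing in $\rho$. We measure $w'(0)$ in the
Fubini--Study metric.

\begin{lem}\label{disk} There is a constant $c=c(r)>0$ such that a generic pair
$(F,x)$ with $x\in H_F$ has the following property.
\begin{itemize}
\item[$(*)$] There are a neighborhood $U$ of $x$ and a constant $K$ such that
every holomorphic map $\gamma=(u,w):\Delta\to H_F$ with $\gamma(0)\in U$
satisfies, for $0<\rho<\rho'<1$,
$$A\log\|w'(0)\|+\delta\,T_w(\rho)\le
c\Big(T_u(\rho')+T_w(\rho')+\log\frac1{\rho'-\rho}\Big)+K\,.$$
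\end{itemize}
\end{lem}

\begin{proof} By Bertini's theorem, we may assume that $H_F$ and its divisor
$D=\{G=0\}$ are smooth and irreducible and meet the affine chart. We may also
assume that $x$ lies in this chart and that $h(F,x)\ne0$. Below, $K$ denotes
various constants independent of $\gamma,\rho,\rho'$.

Let $Q_1,Q_2,\dots$ be the finitely many small elements occurring in
Lemma~\ref{identity}. Their monomials have weight at most a bounded number
$\mu$. Let $\ecal$ be the vector bundle on $H_F$ of polynomials of weight
$\le\mu$ in the $k$-jets. The jet coordinates $u_{ij}$ and $w_{lj}$ have poles
of order $\le j+1$ at infinity. Hence each $Q_\nu$ defines a section of
$\ecal\otimes\ocal(c_1,\delta+c_1)$, with $c_1$ bounded. This section vanishes
along $D$, because $Q_\nu\in\ag$. Therefore
$$P_\nu=Q_\nu/G\in H^0\big(H_F,\ \ecal\otimes\ocal(c_1,c_1-\delta)\big)\,.$$
Write $\|P_\nu\|(t)$ for the Fubini--Study norm of the value of $P_\nu$ on the
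jet of $\gamma$ at $t$. Take $U$ relatively compact in the part of the chart
where $h(F,\cdot)\ne0$. By Lemma~\ref{identity}, for each $\gamma$ there is a
$P=P_\nu$ such that
\begin{equation}\label{lower}
A\log\|w'(0)\|\le\log\|P\|(0)+K\,.
\end{equation}
The function $\|P\|\,\|\bu\|^{c_1}\|\bw\|^{c_1-\delta}$ is the modulus of a
holomorphic function on $\Delta$. Its logarithm is subharmonic, so
\begin{equation}\label{jensen}
\log\|P\|(0)+\delta\,T_w(\rho)\le
\mathcal M_\rho\log\|P\|+c_1\big(T_u(\rho)+T_w(\rho)\big)\,.
\end{equation}

It remains to bound the mean. On $|t|<\rho'$, multiply $\bw$ by $e^{-\chi}$,
where $\chi$ is holomorphic and $\operatorname{Re}\chi$ has boundary values
$\log\|\bw\|$. Then $\|\bw\|\le1$ on this disk, and
$\mathcal M_\rho\log\|\bw\|\ge\log\|\bw(0)\|=-T_w(\rho')$. Put
$\Lambda_w=\max_{0\le j\le k}\|\bw^{(j)}\|/\|\bw\|$. Cauchy's estimates give
\begin{equation}\label{cauchy}
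\mathcal M_\rho\log\Lambda_w\le T_w(\rho')+k\log\frac1{\rho'-\rho}+\log k!\,,
\end{equation}
and the same holds for $u$. Given $t$, choose a standard chart in which the
coordinates of $\gamma(t)$ have modulus $\le1$. Their derivatives of order
$\le k$ at $t$ are at most $K(\Lambda_u\Lambda_w)^k$ in modulus. Since $H_F$ is
compact, it follows that $\|P\|\le K(\Lambda_u\Lambda_w)^{k\mu}$. Together with
\eqref{lower}, \eqref{jensen} and \eqref{cauchy}, this gives $(*)$.
\end{proof}

With the same $A$ and $c$, property $(*)$ makes sense for the zero set $H_F$ of
a form $\sum u_iF_i(w)$ of bidegree $(1,\delta)$ on any product of two
projective spaces. It is invariant under linear changes of coordinates in the
factors, which affect only $K$. It is also inherited by products of linear
subspaces through $x$.

\begin{lem}\label{every} Let $r=N+2n$. For generic forms $F_0,\dots,F_N$ of
degree $\delta$ on $\PP^n$, property $(*)$ holds at every point of
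$H_F\subset\PP^N\times\PP^n$.
\end{lem}

\begin{proof} For $j=n$ or $j=r$, let $V_j$ be the space of tuples
$(F_0,\dots,F_k)$ of polynomials of degree $\le\delta$ on $\C^j$ with
$F_0(0)=0$. These are the tuples for which $H_F$ contains the point
$o=((1:0:\dots:0),0)$ of $\PP^k\times\PP^j$. Let $B_j\subset V_j$ be the
Zariski closure of the set of tuples for which $(*)$ fails at $o$. By
Lemma~\ref{disk} and a change of coordinates, there is an
$\widetilde F\in V_r\setminus B_r$.

We claim that every irreducible component $B$ of $B_n$ has codimension at
least $r-n$ in $V_n$. If $F(0)=0$ for all $F\in B$, the codimension is at least
$k\ge r-n$. Suppose this is not the case. The stabilizer of $o$ in
$GL(k+1)\times GL(n+1)$ is connected, so it preserves $B$. Replacing $F(y)$ by
$F(\lambda y)$ and letting $\lambda\to0$, we see that $B$ contains a nonzero
constant tuple. By the action of $GL(k)$ on $(F_1,\dots,F_k)$, it contains all
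constant tuples in $V_n$. Hence the preimage of $B$ under the morphism
$$\Hom(\C^n,\C^r)\to V_n\,,\qquad\phi\mapsto\widetilde F\circ\phi\,,$$
contains $0$. As $V_n$ is smooth, this preimage has codimension at most
$\codim B$.

If $\phi$ is injective, then $\phi^*:V_r\to V_n$ is a linear surjection, so
taking preimages commutes with taking closures. Since $(*)$ passes from $F$ to
$\phi^*F$, we get $(\phi^*)^{-1}(B_n)\subset B_r$, and so
$\widetilde F\circ\phi\notin B$. The preimage of $B$ thus consists of
noninjective maps, which have codimension $r-n+1$. This proves the claim.

So $B_n$ has codimension at least $N+n+1$ in the space of all $(k+1)$-tuples.
Embed $\PP^N$ in $\PP^k$ by the first $N+1$ coordinates. The translates of
$B_n$ attached to the points of $\PP^N\times\PP^n$ sweep out a constructible
set of positive codimension. A generic tuple avoids this set, and we restrict
it to $\PP^N\times\PP^n$.
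\end{proof}

\smallskip\noindent{\it Proof of Theorem \ref{main}:\/}
Let $r=N+2n$ and $C=\max(r,4c)$, so that $\delta\ge r$ and
$\delta\ge2c(e+1)$. Choose $(F_i)$ as in Lemma~\ref{every}. This choice does not
involve the $g_i$.

Fix $p\in X\setminus Z$, and let $f:\Delta\to X$ be holomorphic with $f(0)$ in a
small neighborhood $U'$ of $p$. The map $u=(g_0\circ f:\dots:g_N\circ f)$
extends holomorphically to $\Delta$, and $(u,f)$ takes values in $H_F$. The
ratio $\|g(\bff)\|/\|\bff\|^e$ is bounded above on $\Delta$ and bounded away from
zero at $0$, uniformly in $f$. Dividing $g(\bff)$ by the common factor of its
entries can only decrease
$\mathcal M_\rho\log\|g(\bff)\|-\log\|g(\bff(0))\|$. Hence $T_u\le eT_f+K$, and
$(*)$ at the point $(g(p),p)$ gives
\begin{equation}\label{half}
A\log\|f'(0)\|+\delta\,T_f(\rho)\le
\frac\delta2\,T_f(\rho')+c\log\frac1{\rho'-\rho}+K\,,
\end{equation}
with $K$ independent of $f$, $\rho$, $\rho'$.

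Let $\rho_j=\frac12-2^{-j-1}$. Apply \eqref{half} with
$(\rho,\rho')=(\rho_j,\rho_{j+1})$, multiply by $2^{-j}$, and sum over $j\ge1$.
Since $T_f(\rho_j)\le T_f(\frac12)<\infty$, the characteristic terms telescope,
and we obtain
$$A\log\|f'(0)\|+\frac\delta2\,T_f(\rho_1)\le K'\,.$$
Thus $\|f'(0)\|\le K''$, with $K''$ independent of $f$. Composing with
automorphisms of $\Delta$, we see that every holomorphic $f:\Delta\to X$
satisfies $(1-|t|^2)\|f'(t)\|\le K''$ whenever $f(t)\in U'$. A chain of disks
from $p$ to $q\ne p$ must leave a small ball about $p$ contained in $U'$, so its
Poincar\'e length has a positive lower bound. Hence $d_X(p,q)>0$.

Next let $\Gamma\subset X$ be an irreducible curve not contained in $Z$. By what
we have just proved, its geometric genus $\mathsf g$ is at least $2$. Let
$f:\Delta\to\Gamma$ be the universal covering of its normalization, arranged so
that $f(0)\notin Z$ and $f'(0)\ne0$. Put $\lambda=\deg\Gamma/(2\mathsf g-2)$. On
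the normalization, the Fubini--Study form is cohomologous to $\lambda$ times the
Poincar\'e area form of total mass $2\mathsf g-2$. Therefore
$\log\|\bff\|+\lambda\log(1-|t|^2)$ is the sum of a harmonic function and a
bounded function, and
$$T_f(\rho)=\lambda\log\frac1{1-\rho}+O(1)\,.$$
Take $\rho'=(1+\rho)/2$ in \eqref{half} and let $\rho\to1$. We get
$\lambda\le2c/\delta\le1$, as required.

For the last assertion, choose $e$ so that the ideal of $Z$ is generated in
degrees $\le e$, and let the $g_i$ span its part of degree $e$. Then
$(F_i)\mapsto\sum g_iF_i$ is a linear surjection onto its part of degree
$e+\delta$.\qed

\bigskip\noindent{\it Proof of Theorem \ref{explicit}:\/}
We impose two conditions.
\begin{enumerate}
\item[(i)] Any $n$ of the forms $b_j\ell_j$ have only finitely many common zeros
outside $Z$.
\item[(ii)] Let $(i_s,j_s)$, $1\le s\le2n-1$, be the edges of a rooted forest on
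$\{1,\dots,m\}$, directed away from the roots. Then for every
$\mu\in\C^{2n-1}$, the forms $\ell_{j_s}-\mu_s\ell_{i_s}$ span a space of
dimension at least $n$.
\end{enumerate}
Condition (i) is generic because the $g_i$ have no common zero outside $Z$. For
(ii), fix the forest and $\mu$. As the $\ell_j$ vary, the coefficients of the
forms $\ell_{j_s}-\mu_s\ell_{i_s}$ run over all $(2n-1)\times(n+1)$ matrices.
Those of rank $<n$ have codimension $2n$, whereas $\mu$ has only $2n-1$
parameters. There are finitely many forests, so (ii) is generic as well.

Suppose that $f:\C\to X$ is an entire curve not contained in $Z$. Replacing
$f(t)$ by $f(e^t)$, we may assume that $\log\rho=o(T_f(\rho))$. By (i), at least
$m-n+1=4n-3$ of the functions $\phi_j=b_j(\bff)\ell_j(\bff)^\delta$ are not
identically zero. Their sum vanishes, so each of them belongs to a minimal
linearly dependent subfamily $(\phi_j)_{j\in J}$, with $q=|J|\ge2$.

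Fix such a $J$. Let $(\psi_j)_{j\in J}$ be a reduced representation of the curve
$(\ell_j(\bff))_{j\in J}$, and let $T_J$ be its characteristic. The curve
$\phi=(b_j(\bff)\psi_j^\delta)_{j\in J}$ is linearly nondegenerate in a
$\PP^{q-2}$, in which the $q$ coordinate hyperplanes are in general position.
By Cartan's second main theorem \cite{Ca}, $T_\phi$ is at most the sum of the
counting functions of these hyperplanes, truncated at level $q-2$, up to an
error $O(\log\rho+\log^+T_\phi)$ for $\rho$ outside a set of finite measure.
(If $q=2$, then $\phi$ is constant.) By the first main theorem, this gives
$$T_\phi\le qe\,T_f+q(q-2)\,T_J+o(T_f)\,.$$
Multiplying the $j$-th coordinate of $\phi$ by
$\prod_{i\in J\setminus\{j\}}b_i(\bff)$ yields the curve $(\psi_j^\delta)$. Hence
$\delta T_J\le T_\phi+(q-1)e\,T_f+O(1)$, and so
\begin{equation}\label{slow}
(\delta-m^2)\,T_J\le(2m-1)e\,T_f+o(T_f)\,.
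\end{equation}

Join two indices when they lie in a common set $J$. The resulting graph has at
least $4n-3$ vertices, none of them isolated, so it contains a forest with
$2n-1$ edges $(i_s,j_s)$. Put $\mu_s=\ell_{j_s}(\bff)/\ell_{i_s}(\bff)$. Each
$T_{\mu_s}$ is at most $T_J+O(1)$ for some $J$. The forms
$\ell_{j_s}-\mu_s\ell_{i_s}$ annihilate $\bff$, and by (ii), some $n$ of them are
independent over the field of meromorphic functions. By Cramer's rule, $\bff$
is proportional to a vector of polynomials in the corresponding $n$ functions
$\mu_s$, of degree $\le1$ in each. Thus $T_f\le n\max_JT_J+O(1)$. Now
\eqref{slow} implies $\delta-m^2\le(2m-1)ne$, contrary to hypothesis.

Finally, $m^2+2mne+e\le5n^2(2e+5)$, which gives the stated degrees.\qed

\bigskip\noindent{\it Proof of Corollary \ref{reduction}:\/}
We recall the Bertini argument of \cite{KA}. Let $Z_j$ be the set of points
where the tangent space of $Z\subset\PP^n$ has dimension $j$, and suppose that
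\begin{equation}\label{bertini}
\dim Z_j+j<n\qquad\text{whenever }Z_j\ne\emptyset\,.
\end{equation}
At a point of $Z_j$, the differential of $\sum g_iF_i$ runs over the conormal
space of $Z$, so a singularity there imposes $n-j$ conditions. Thus a generic
$X$ is smooth along $Z$. It is smooth elsewhere by the usual Bertini theorem.
Condition \eqref{bertini} holds for any $Z$ once $n$ is large enough, and it
holds for a smooth $\nu$-fold embedded in $\PP^{2\nu+1}$. Theorem~\ref{main} now
provides $X$. If $Z$ is hyperbolic, then $X$ has no entire curves, and it is
hyperbolic by Brody's theorem.

The conclusions of (a), (b), (c) pass from $X$ to $Z$, so it suffices to check
that the hypotheses pass from $Z$ to $X$. For (a), a nonconstant image of an
abelian variety in $X$ is covered by entire curves, and hence lies in $Z$. For
(b), we can take the $F_i$ with rational coefficients, so that $X$ is defined
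over the same field as $Z$. For (c), the hypothesis is an inequality
$2\mathsf g-2\ge\varepsilon\deg\Gamma$ for all curves $\Gamma$, with a fixed
$\varepsilon>0$. Theorem~\ref{main} supplies it for the curves not in $Z$.\qed

\bigskip\noindent{\it Proof of Corollary \ref{rational}:\/}
For an indecomposable principally polarized abelian threefold $(\mathcal
A,\Theta)$, the system $|2\Theta|$ embeds the Kummer variety $\mathcal
A/\{\pm1\}$ in $\PP^7$ \cite[\S4.8]{BL}. It has finitely many singular points,
each with a tangent space of dimension $6$, so \eqref{bertini} holds. Take a
family $Z_t\subset\PP^7$ of such Kummer varieties over an irreducible variety
$T$ that dominates the moduli space. After shrinking $T$, we may assume that
$Z_t$ is defined by forms $g_{0,t},\dots,g_{N,t}$ of a fixed degree $e$ that
depend regularly on $t$.

Let $d\ge(C+1)e$. Let $S$ be the set of pairs $(t,F)$ such that $F$ lies in the
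open set of Theorem~\ref{main} for $\delta=d-e$ and
$X=\{\sum g_{i,t}F_i=0\}$ is smooth. Then $S$ is an irreducible variety
dominating $T$, and $X$ contains a rational curve if and only if $Z_t$ does. If
$\mathcal A_t$ contains an elliptic curve, then $Z_t$ contains a rational
curve, and such threefolds are dense in the moduli space. By a theorem of Pirola
\cite{Pi}, the Kummer variety of a very general abelian variety of dimension
$\ge3$ contains no rational curve. So the subset of $S$ where $X$ contains a
rational curve is Zariski dense and has Zariski dense complement. It is
therefore not constructible. The second assertion follows, since containing a
rational curve of degree at most a given number is a constructible
condition.\qed

\begin{rem} Both theorems pass by restriction to any projective variety
$Y\subset\PP^n$. For example, in Theorem~\ref{main}, $X\cap Y$ is hyperbolic
modulo $Z\cap Y$. Some lower bound on $\delta=d-e$ is necessary: for $N=0$ the
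hypersurface $X$ is the union of $Z$ and a generic hypersurface of degree
$\delta$, which contains a line if $\delta\le2n-3$. Our bounds on $\delta$ grow
with $e$, and we do not know whether a bound depending only on $n$ suffices.
\end{rem}

\end{document}
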